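# Four unknowns for Hilbert's tenth problem, and two quantifiers for arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every recursively enumerable set is defined by a Diophantine equation in four natural-number unknowns. We also prove that every such set is defined by a formula $\exists v\,\forall x\,[W(a,v,x)>0]$ with $W$ a polynomial; here the number of quantifiers is optimal. Hence the Diophantine prefixes ∃∀∃ and ∀∃∃ are undecidable. This settles the mixed cases left open by Jones in 1981 and disproves a conjecture of Rojas.

## 1. Introduction

Quantifiers range over $\mathbb N=\{0,1,2,\dots\}$. A quantifier prefix is *decidable* if some algorithm decides all sentences consisting of that prefix followed by a polynomial equation with integer coefficients. By the Davis–Putnam–Robinson–Matiyasevich (DPRM) theorem [2, 5], every recursively enumerable (r.e.) set is Diophantine. Rojas [10] asks where the boundary of decidability lies in low dimensions. The question has two classical forms.

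**The number of unknowns.** Matiyasevich and Robinson [8] showed that 13 natural-number unknowns suffice to define any r.e. set. Matiyasevich reduced this to 9 (see [4]). In 2026 Sun [13] obtained 8 natural or 9 integer unknowns. Sun and Xie then obtained 5 integer unknowns, which also gives 5 natural ones. I know their work only through its description in [14, §1], and have not been able to compare its methods or any further statements with those below.

**Mixed prefixes.** Davis [1] showed that every r.e. set has the form
$$\exists v\ \forall x\le v\ \exists y_1\cdots\exists y_k\ [F=0].$$
R. M. Robinson [9] obtained $k=4$, and Matiyasevich [6] obtained $k=2$. Matiyasevich and Robinson [7] defined every r.e. set by three quantifiers in front of a polynomial inequality.

Jones's classification [3] shows that ∀∃ is decidable. It left open ∀∃∃, ∃∀∃, and ∃∀∃ with bounded ∀; these are still listed as open in [12, §1]. Rojas proved that ∃∀∃ is generically decidable [11], studied its complexity for irreducible nonsingular non-ruled surfaces [10], and conjectured that it is decidable in general [11, Conjecture 3].

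We prove the following.

**Theorem 1.** For every r.e. set $A\subseteq\mathbb N^r$ there is a polynomial $F$ with integer coefficients such that
$$a\in A\iff\exists z_1\,\exists z_2\,\exists z_3\,\exists z_4\ [F(a,z_1,z_2,z_3,z_4)=0].$$

**Theorem 2.** For every r.e. set $A\subseteq\mathbb N^r$ there is a polynomial $W$ with integer coefficients such that
$$a\in A\iff\exists v\,\forall x\ [W(a,v,x)>0]\iff\exists v\,\forall x\le v\ [W(a,v,x)>0].$$

**Corollary 3.**

1. The prefixes ∃∀∃ (with ∀ bounded or not) and ∀∃∃ are undecidable. Davis's normal form holds with $k=1$.
2. Delete the final universal quantifiers of a prefix, which does not affect decidability. If what remains is empty, ∃ or ∀∃, the prefix is decidable. In all other cases it is undecidable, except possibly for ∃∃, ∃∃∃, ∀∀∃ and ∀∀∀∃.
3. For $n\ge1$, the $\Sigma_n$ sets are exactly those defined by $n+1$ alternating single quantifiers, the first existential, in front of one polynomial inequality.

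*Proof.* (1) Theorem 2 gives
$$a\in A\iff\exists v\,\forall x\,\exists y\,[W=y+1],\qquad a\notin A\iff\forall v\,\exists x\,\exists y\,[W+y=0].$$
In the first formula we may also impose $x\le v$.

(2) A final $\forall x$ is removed by taking the sum of the squares of the coefficients of the powers of $x$. The prefixes ∃∀∃, ∀∃∃, $\exists^4$ and $\forall^4\exists$ are undecidable; for the last, use $F^2=y+1$. So is every prefix containing one of them as a subsequence. The only other words ending in ∃ are the six listed. The case ∀∃ is in [3].

(3) Apply Theorem 2, or its negation, to the innermost $\Sigma_1$ or $\Pi_1$ relation. Conversely, one quantifier in front of a polynomial inequality defines a decidable relation. ∎

In particular, two quantifiers are necessary in Theorem 2. For fixed $a$, the surface $W=y+1$ is isomorphic to the affine plane, so the hypothesis "non-ruled" in [10] cannot be dropped. I do not improve the bound of five for unknowns ranging over $\mathbb Z$.

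**Credit.** The only substantial inputs are DPRM and Dirichlet's theorem on primes in progressions. Section 3 takes sparse digit codes and the device of forbidden intervals from [7]. Section 4 uses the Pell congruences of Matiyasevich, J. Robinson and Davis, and Lemma 9 is a variant of the relation-combining theorem of [8]. Sections 3 and 4 are independent, and each has its own notation.

## 2. Diagonal systems

Using an injective polynomial map $\mathbb N^r\to\mathbb N$, we may assume $A\subseteq\mathbb N$.

**Lemma 4.** There are $n\ge1$ and finitely many equations
$$\sum_{j=0}^n\lambda_jq_j^{\,s}=0,\qquad s\in\{1,2\},\quad\lambda_j\in\mathbb Z+\mathbb Za,\tag{2.1}$$
that have a common integer solution with $q_0=1$ if and only if $a\in A$.

*Proof.* Take a Diophantine definition of $A$ with integer unknowns and name all intermediate results. This gives equations of the forms $q_i=aq_0$, $q_i+q_j=q_k$ and $q_iq_j=q_kq_0$. The last is equivalent to
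$$(q_i+q_j)^2-q_i^2-q_j^2=(q_k+q_0)^2-q_k^2-q_0^2.$$
Introduce new unknowns for the two sums. ∎

Implied constants, and the meaning of "large", depend only on $A$. The exception is when we construct witnesses from a given solution of (2.1); then they may also depend on $a$, on that solution, and on choices already made.

## 3. Two quantifiers

Write $\|z\|$ for the distance from $z$ to $\mathbb Z$. We encode a solution of (2.1) in one real number $t$, so that products of the unknowns appear in the fractional parts of powers of $t$. We then take $t=v^{1/K}$.

Multiply the linear equations in (2.1) by $q_0$ and add the equation $q_0^2=1$. By homogeneity, $a\in A$ if and only if the resulting system
$$g_r(q):=\sum_{i\le j}g_{rij}q_iq_j=\gamma_r\qquad(r=1,\dots,R)\tag{3.1}$$
has an integer solution. Here $g_{rij}\in\mathbb Z+\mathbb Za$ and $\gamma_r\in\{0,1\}$.

### 3.1 Reading off products

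Put
$$N_j=10\cdot2^n+5\cdot2^j,\qquad L=N_n,\qquad h_{ij}=N_i+N_j-4.$$
The sums $N_i+N_j$ with $i\le j$ are distinct multiples of 5, and $L<h_{ij}\le2L-4$. Let $D>0$ be a common multiple of all $N_j$ and all $h_{ij}(h_{ij}-L)$. Define
$$\varphi_{ij}(t)=\kappa_{ij}\frac{2L^2\,t^{h_{ij}}}{h_{ij}(h_{ij}-L)},\qquad f_r(t)=rt^{2L}+\sum_{i\le j}g_{rij}\varphi_{ij}(t)-2\gamma_rt^{-4},$$
where $\kappa_{ii}=2$ and $\kappa_{ij}=1$ for $i<j$.

Let $b$ be a large multiple of $D$, let $t>a$, and define $\delta$ by $t^L=b^L(1+\delta)$. Suppose that $\delta=O(b^{1-N_0})$. For fixed $h$,
$$t^h=b^h\Big(1+\frac hL\delta+\frac{h(h-L)}{2L^2}\delta^2+O(|\delta|^3)\Big).\tag{3.2}$$
Since $N_j\mid b$ and $2N_0\ge L+2$, this gives
$$\frac L{N_j}t^{N_j}\equiv b^{N_j}\delta+O(b^{N_j-L})\pmod1.\tag{3.3}$$

Suppose further that
$$\delta=\sum_{j=0}^nq_jb^{-N_j}+O(b^{-3L}),\qquad q_j\in\mathbb Z,\quad q_j=O(b).\tag{3.4}$$
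Expand $\varphi_{ij}(t)$ by (3.2), with $h=h_{ij}$.

- The constant term is an integer.
- The linear term is an integer plus $O(b^{-L})$, because $h>L$ and $D\mid b$.
- The remainder is $O(b^{h+3-3N_0})=O(b^{-16})$.
- The quadratic term is $\kappa_{ij}\sum_{i',j'}q_{i'}q_{j'}b^{h-N_{i'}-N_{j'}}+O(b^{-L})$. Every exponent here is congruent to $-4$ modulo 5, and it equals $-4$ only when $\{i',j'\}=\{i,j\}$.

Hence $\varphi_{ij}(t)\equiv2q_iq_jb^{-4}+O(b^{-7})\pmod 1$. Also $\|t^L\|=O(b^{-2L})$, so $\|t^{2L}\|=O(b^{-L})$. Since $g_{rij}=O(b)$, we obtain
$$f_r(t)\equiv2\big(g_r(q)-\gamma_r\big)b^{-4}+O(b^{-6})\pmod1.\tag{3.5}$$

Consider the conditions

- (i) $\|t/D\|<t^{2-N_0}$;
- (ii) $\|(L/N_j)t^{N_j}\|<t^{1+N_j-N_{j+1}}$ for $0\le j<n$;
- (iii) $\|t^L\|<t^{-2L}$;
- (iv) $\|f_r(t)\|<t^{-5}$ for $1\le r\le R$.

Fix a prime $K>3L$ and a large integer $t_0$.

**Lemma 5.** If some real $t>t_0+a$ satisfies (i)–(iv), then $a\in A$. Conversely, if $a\in A$, there are arbitrarily large integers $v$, not $K$-th powers, such that $t=v^{1/K}$ satisfies (i)–(iv).

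*Proof.* Assume (i)–(iv), and let $b$ be the multiple of $D$ nearest to $t$. By (i), $\delta=O(b^{1-N_0})$. Let $B_j$ be the integer nearest to $b^{N_j}\delta$. By (ii) and (3.3),
$$b^{N_j}\delta-B_j=O(b^{1+N_j-N_{j+1}})\qquad(j<n).$$
Thus the integers $q_0=B_0$ and $q_{j+1}=B_{j+1}-b^{N_{j+1}-N_j}B_j$ are $O(b)$. By (iii),
$$\sum_jq_jb^{-N_j}=B_nb^{-L}=\delta+O(b^{-3L}).$$
So (3.4) holds, and therefore so does (3.5). The right side of (3.5) is $O(1/b)$, so (iv) forces $g_r(q)-\gamma_r=O(1/b)$. This integer must vanish, and $a\in A$.

Conversely, fix a solution $q$ of (3.1), and let $b\to\infty$ through multiples of $D$. Choose an integer $v$, not a $K$-th power, within distance 2 of
$$b^K\Big(1+\sum_jq_jb^{-N_j}\Big)^{K/L}.$$
For $t=v^{1/K}$ we have $\delta=\sum_jq_jb^{-N_j}+O(b^{-K})$. By (3.3) and (3.5), the left sides of (i)–(iv) are respectively
$$O(b^{1-N_0}),\qquad O(b^{N_j-N_{j+1}}),\qquad O(b^{L-K}),\qquad O(b^{-6}).$$
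So all the conditions hold for large $b$. ∎

### 3.2 Proof of Theorem 2

Each condition has the form $\|f\|<\eta$, with $f,\eta\in\mathbb Q[a,t,t^{-1}]$. For $t>t_0+a$ we have $0<\eta<1/2$, and the condition says that the interval $[f+\eta,\,f+1-\eta]$ contains no integer.

The functions $f$ are $t/D$, the $(L/N_j)t^{N_j}$ for $j\le n$, and the $f_r=rt^{2L}+O(t^{2L-3})$. Since $t_0$ is large, the intervals are pairwise disjoint and lie in $[1,t^{2L+1}]\subseteq[1,t^K]$.

Take the product
$$\prod(x-f-\eta)(x-f-1+\eta)$$
over all the conditions. Multiply it by a positive integer and a power of $t$ to obtain $\Phi\in\mathbb Z[a,t,x]$. For $t>t_0+a$, we have $\Phi(a,t,x)>0$ exactly when $x$ lies in none of the intervals.

Define $W_0\in\mathbb Z[a,v,x]$ by
$$W_0(a,t^K,x)=\prod_{\zeta^K=1}\Phi(a,\zeta t,x).$$
Let $t=v^{1/K}$. Since $K$ is odd, the factors with $\zeta\ne1$ come in complex conjugate pairs. Hence $W_0>0$ implies $\Phi>0$. If $v$ is not a $K$-th power, then $T^K-v$ is irreducible and $W_0$ is the norm of $\Phi$ from $\mathbb Q(t)$ to $\mathbb Q$. In that case $\Phi>0$ also implies $W_0>0$.

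Finally, put $v_0=(t_0+a)^K$ and
$$W=x\,(v+v_0+1)(2W_0-1)+v-v_0.$$
For $x=0$, the inequality $W>0$ says $v>v_0$. For $x\ge1$ it says $W_0>0$.

If $W>0$ for all $x\le v$, then $t>t_0+a$ and none of the intervals contains an integer. So $a\in A$ by Lemma 5. If $a\in A$, Lemma 5 supplies $v$ with $W>0$ for all $x\in\mathbb N$. This proves both equivalences. ∎

## 4. Four unknowns

Three unknowns do the work: a Pell number with index $m$, an integer $c$, and a second Pell number with index $k$. The argument has four steps.

1. The residues $e_j$ of $k$ modulo several linear functions of $m$ supply as many hidden integers as we need. One congruence and a bound on $c$ force $c$ to be an explicit function of the $e_j$.
2. Further congruences force $e_j=lq_j$, where $l$ is a large divisor of $m$.
3. The equations (2.1) are tested modulo powers of a factor, depending on $l$, of a number depending only on $m$.
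4. The fourth unknown combines all the conditions into one equation.

### 4.1 Pell numbers

Let $\varepsilon=2+\sqrt3$ and $\mathcal O=\mathbb Z[\sqrt3]$. Write $\varepsilon^b=x_b+y_b\sqrt3$ for $b\in\mathbb Z$. A bar denotes conjugation in $\mathbb Q(\sqrt3)$.

For $k\ge0$ define $\chi_k,\psi_k\in\mathbb Z[G]$ by
$$\chi_k+\psi_k\sqrt{G^2-1}=\big(G+\sqrt{G^2-1}\big)^k.$$
For an integer $G\ge2$, the integer solutions of $P^2-(G^2-1)Q^2=1$ with $Q\ge0$ are the pairs $(\pm\chi_k(G),\psi_k(G))$. Moreover,
$$(\chi_k,\psi_k)(1)=(1,k),\qquad(\chi_k,\psi_k)(2)=(x_k,y_k),\qquad\chi_k(x_b)=x_{bk},\qquad y_b\psi_k(x_b)=y_{bk}.\tag{4.1}$$

For a prime $r>3$, the order of $\varepsilon$ modulo $r$ divides $r^2-1$. For $r=2,3$ it divides 6. Therefore:

(∗) If a prime $\ell>3$ divides the order of $\varepsilon$ modulo a prime $r$, then $r\equiv\pm1\pmod\ell$.

For odd $d\ge3$ put
$$S_d(Z)=\sum_{|i|\le(d-1)/2}Z^i.$$
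Then $S_d(\varepsilon^b)$ is an odd integer greater than $\varepsilon^{(d-1)|b|/2}$, and it divides $\varepsilon^{db}-1$ in $\mathcal O$.

**Lemma 6.** Let $d$ be an odd prime.

(a) If $b>0$ is odd, then $x_\alpha\equiv x_\beta\pmod{S_d(\varepsilon^b)}$ if and only if $\alpha\equiv\pm\beta\pmod{db}$.

(b) Let $d>\varepsilon^{11}$ and $1\le b\le11$. The order of $\varepsilon$ modulo any prime factor of $S_d(\varepsilon^b)$ is a multiple of $d$ and divides $db$.

(c) Let $l\ne0$ and $S=S_d(\varepsilon^l)$. If $d\nmid l'$, then $S\mid S_d(\varepsilon^{ll'})$. Suppose that $d\nmid S$, and let
$$Y=\sum_j\lambda_j\,y_{dlq_j}^{\,s},\qquad\lambda_j,q_j\in\mathbb Z,\quad s\ge1.$$
Then $S^s\mid Y$, and $S^{s+1}\mid Y$ if and only if $S\mid\sum_j\lambda_jq_j^s$.

*Proof.* (a) The "if" part is clear. Conversely, $S=S_d(\varepsilon^b)$ divides
$$2x_\alpha-2x_\beta=\varepsilon^{-\alpha}(\varepsilon^{\alpha+\beta}-1)(\varepsilon^{\alpha-\beta}-1).$$
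Since $\varepsilon^{db}\equiv1\pmod S$, it also divides $(\varepsilon^{g_+}-1)(\varepsilon^{g_-}-1)$, where $g_\pm=\gcd(db,\alpha\pm\beta)$. If neither $g_\pm$ equals $db$, both are at most $db/3$. Taking norms then gives the contradiction
$$S^2<\varepsilon^{2db/3}\le\varepsilon^{(d-1)b}<S^2.$$

(b) The order modulo a prime factor $r$ divides $db$. If it divided $b$, then $S_d(\varepsilon^b)\equiv d\pmod r$, so $r=d$. We would also have $r\mid y_b$, although $0<y_b<d$.

(c) Put $Z=\varepsilon^l$. The first assertion holds because $Z^d\equiv1\pmod S$ and multiplication by $l'$ permutes the residues modulo $d$.

Next, $w=y_{dl}/S$ is an integer, and $2\sqrt3\,w$ is a unit times $(Z^d+1)(Z-1)$. The first factor is congruent to 2 modulo the odd number $S$. The second is invertible modulo $S$, because $S\equiv d\pmod{Z-1}$. So $\gcd(w,S)=1$.

Finally, $x_{dl}\equiv1\pmod S$, so (4.1) gives $y_{dlq}/y_{dl}\equiv q\pmod S$ for all $q\in\mathbb Z$. Thus $Y/S^s$ is an integer congruent to $w^s\sum_j\lambda_jq_j^s$ modulo $S$. ∎

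Fix an infinite sequence $\mathcal P$ of primes, starting above $\varepsilon^{11}$, in which the successor of $d$ exceeds $S_d(\varepsilon)$. Lemma 6(b) and (∗) give two facts.

- **(P1)** Numbers $S_d(\varepsilon^b)$ and $S_{d'}(\varepsilon^{b'})$, with distinct $d,d'\in\mathcal P$ and $1\le b,b'\le11$, are coprime.
- **(P2)** For $d\in\mathcal P$, every prime factor of $S_d(\varepsilon)$ exceeds $d$. Hence $S_d(\varepsilon)$ is prime to $3\cdot5\cdot7\cdot11$ and to every member of $\mathcal P$.

By (P1), there are also infinitely many primes modulo which $\varepsilon$ has odd order.

### 4.2 A Chinese remainder theorem on the Pell conic

Let $\mathcal A=\mathbb Z[x,y]/(x^2-3y^2-1)$ and $u=x+y\sqrt3$. The elements of $\mathcal A_{\mathbb Q}=\mathcal A\otimes\mathbb Q$ are the Laurent polynomials $f=\sum\gamma_iu^i$ over $\mathbb Q(\sqrt3)$ with $\gamma_{-i}=\bar\gamma_i$. Let $\deg f$ be the largest exponent that occurs. Write $f[m]\in\mathbb Q$ for the value at $u=\varepsilon^m$, and put
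$$\mathcal R=\{f\in\mathcal A_{\mathbb Q}:f[1]\in\mathbb Z\}.$$
This ring has three properties that we use.

**(R1)** Given $f\in\mathcal R$ and $b\ge1$, there is $\mu$ such that $f[m]$ is an integer congruent to $f[1]$ modulo $b$ whenever $m\equiv1\pmod\mu$.

This holds because the powers of $\varepsilon$ are periodic to every modulus.

**(R2)** If $f,f'\in\mathcal R$ have no common zero $u\in\mathbb C^*$, and $\gcd(f[1],f'[1])=1$, then they generate the unit ideal of $\mathcal R$.

Indeed, the ideal contains a positive integer, by the Nullstellensatz. It therefore contains the $\mathbb Q$-vector space $\{h:h[1]=0\}$. So it contains $f[1]$ and $f'[1]$, and hence 1.

**(R3)** If $0\ne E\in\mathcal R$, every class in $\mathcal R/E\mathcal R$ has a representative of degree at most $\deg E$.

Indeed, cancelling extreme terms gives $f=hE+f_1$ in $\mathcal A_{\mathbb Q}$ with $\deg f_1\le\deg E$. Take the representative $f_1+h[1]E$.

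### 4.3 The construction

Let $J=n+1$ and $I=\{0,2,4,6,10\}$. The hidden integers will be $e=(e_0,\dots,e_J)$.

**Tests.** We use the following finite list of tests $\tau$. Each test has its own prime $d=d_\tau\in\mathcal P$, a modulus $E_\tau\in\mathcal A$, and a target $Y_\tau(e)$. The last two columns are congruences modulo $E_\tau$; the quantities $G$ and $\pi$ in them are defined below.

| Test | $E_\tau$ | $Y_\tau(e)$ | Residue of $G$ | Requirement |
|---|---|---|---|---|
| O | $S_d(u)$ | $0$ | $1$ | $P\equiv1$ |
| A$_i$, $i\in I$ | $S_d(\varepsilon^iu)$ | $x_{e_J}$ | $2$ | $\pi P\equiv c$ |
| B$_i$, $i\in I$ | $S_d(\varepsilon^iu)$ | $x_{e_0}$ | $c/\pi$ | $P\equiv x_m$ |
| C$_j$, $1\le j\le n$ | $S_d(u)$ | $x_{e_j}$ | $c/\pi$ | $P\equiv1$ |
| D, one for each equation (2.1) | $S_d(u)^{s+1}$ | $\sum_{j=0}^n\lambda_jy_{de_j}^{\,s}$ | $1$ | $c(1-Qc)\equiv0$ |

Put $E=\prod_\tau E_\tau$, $g=\deg E$ and $\Delta=2\max_\tau d_\tau$. By (4.1), we can write
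$$Y_\tau(e)=\sum_{j=0}^JY_{\tau j}(x_{e_j},y_{e_j}),$$
where each polynomial $Y_{\tau j}$ has degree at most $\Delta$ and coefficients in $\mathbb Z+\mathbb Za$.

**Constants.** Put
$$t_0=g+2\Delta+3,\qquad N=2(J+1)(2t_0+1)(2\Delta+1).$$
For $0\le j\le J$ put
$$C_j=t_j+(N+1)(2g+1)+1,\qquad t_{j+1}=t_0+\Delta C_j,$$
and let $K=t_{J+1}+1$.

**Moduli for the hidden integers.** Choose distinct unused members $2K+\nu_0,\dots,2K+\nu_J$ of $\mathcal P$, with $\nu_j>2K$. The $\nu_j$ are odd. Put $L_j(m)=2Km+\nu_j$. Since $S_{2b+1}(\varepsilon)=y_b+y_{b+1}$, there are $M_j\in\mathcal A$ with
$$M_j[m]=S_{L_j(m)}(\varepsilon)\asymp\varepsilon^{Km}.$$
Put $M=\prod_jM_j$.

The zeros of $M_j$ satisfy $|u|=\varepsilon^{-\nu_j/(2K)}$, and $\nu_j/(2K)$ is not an integer. The zeros of $E_\tau$ are primitive $d_\tau$-th roots of unity times an integral power of $\varepsilon$. So no two of these moduli share a zero. By (P1) and (R2), all the $M_j$ and $E_\tau$ are pairwise comaximal in $\mathcal R$.

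**Coding polynomials.** By the Chinese remainder theorem and (R3), choose $\theta_{\tau j}\in\mathcal R$ of degree at most $g$ such that $\theta_{\tau j}M/M_j$ is 1 modulo $E_\tau$ and 0 modulo every other $E_{\tau'}$. Put
$$\Theta_j(X,Y)=\sum_\tau\theta_{\tau j}Y_{\tau j}(X,Y),$$
$$W_0=Ex^{\Delta+2},\qquad W_j=-Ex^2\quad(1\le j\le n),\qquad W_J=-Ex^{\Delta+2}.$$

Substitute $(X,Y)=(x_b,y_b)$ in $EX$, $\Theta_j$ and $W_j\chi_\Delta(X)$, and expand them formally as Laurent polynomials in $u$ and $\varepsilon^b$. Choose a positive integer $\delta$ that multiplies all their coefficients into $\mathcal O+\mathcal Oa$. Choose a prime $p\nmid2\delta E[1]$ modulo which $\varepsilon$ has odd order. Put $\pi=p^{J+1}$ and
$$\Psi_j(X,Y)=p^jEX+\pi\big(\Theta_j(X,Y)+W_j\chi_\Delta(X)\big),\qquad\Gamma=W_0M/M_0.$$

**The second Pell parameter.** By (R2), $\pi$ is invertible modulo $E$. Choose $G_0,G_1\in\mathcal R$ so that the polynomial
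$$G=G_0+G_1c$$
is congruent to 2 modulo $M$ and has the residues shown in the table. After adding a high power of $ME$ to each, we may assume that $G_0[m],G_1[m]\ge2$ for large $m$.

**Admissible indices.** Choose $\mu$ so that every positive $m\equiv1\pmod\mu$ has the following properties, and call such $m$ *admissible*.

- **(A1)** The chosen elements of $\mathcal R$ have integer values at $m$, and the congruences above hold for these values. The numbers $M_j[m]$ and $E_\tau[m]$ are pairwise coprime, and $p\nmid E[m]$.
- **(A2)** The numbers $m+i$ $(i\in I)$, $L_j(m)$ and $d_\tau$ are pairwise coprime. In particular, $m$ is odd.
- **(A3)** Each $S_{d_\tau}(\varepsilon^m)$ is prime to every $d_{\tau'}$.

For (A1), apply (R1) to the finitely many elements involved, including those that witness the congruences and comaximality. For (A3), use (R1) and (P2). In (A2), a prime dividing two of the numbers divides a fixed nonzero integer, which we make a divisor of $\mu$. It then divides the corresponding values at $m=1$. Those values are $1,3,5,7,11$ and distinct members of $\mathcal P$, so this is impossible.

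From now on, elements of $\mathcal R$ are evaluated at an admissible $m$, and we usually omit $[m]$.

**The system $\Sigma(a,m)$.** The unknowns are integers $c,P,Q$ with $Q\ge0$. The system consists of the requirements of all the tests, together with
$$(a+1)^\Delta\Gamma\le c\le2x_m^{\Delta+1}\Gamma,\tag{4.2}$$
$$P^2-(G^2-1)Q^2=1,\tag{4.3}$$
$$c\equiv\sum_{j=0}^J\Psi_j(P,Q)\,M/M_j\pmod M.\tag{4.4}$$

**Proposition 7.**

(a) If $m$ is large and admissible, $x_m>a$, and $\Sigma(a,m)$ is solvable, then $a\in A$.

(b) If $a\in A$, there are arbitrarily large admissible $m$ for which $\Sigma(a,m)$ has a solution with $c\le x_m^\Delta\Gamma$.

For the proof, define the *code* of $e\in\mathbb Z^{J+1}$ by
$$c(e)=\sum_{j=0}^J\Psi_j(x_{e_j},y_{e_j})\,M/M_j.$$
The choice of the $\theta_{\tau j}$ gives
$$c(e)\equiv\pi Y_\tau(e)\pmod{E_\tau}.\tag{4.5}$$
If $x_m>a$, then $\Theta_j(x_b,y_b)=O(x_mEx_{\Delta b})$, while $|W_j|\ge Ex_m^2$. Hence, uniformly in $b\in\mathbb Z$,
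$$\Psi_j(x_b,y_b)=\pi W_jx_{\Delta b}\big(1+O(1/x_m)\big).\tag{4.6}$$
For large $m$ it follows that
$$\frac{c(e)}\Gamma=\alpha_0x_{\Delta e_0}-\alpha_Jx_{\Delta e_J}-x_m^{-\Delta}\sum_{j=1}^n\alpha_jx_{\Delta e_j},\tag{4.7}$$
where the real numbers $\alpha_j$ lie between fixed positive constants.

### 4.4 Proof of Proposition 7(a)

Since $c>0$, we have $G\ge2$. Thus $(P,Q)=(\pm\chi_k(G),\psi_k(G))$ for some $k\ge0$. Test O and (4.1) force the plus sign.

Choose $e_j\equiv k\pmod{L_j}$ with $|e_j|\le(L_j-1)/2$. Modulo $M_j$ we have $G\equiv2$ and $\varepsilon^{L_j}\equiv1$, so $(P,Q)\equiv(x_{e_j},y_{e_j})$. By (4.4) and (4.2),
$$\sum_{j=0}^J\frac{\Psi_j(x_{e_j},y_{e_j})}{M_j}\equiv\frac cM\pmod1,\qquad\frac cM=O(\varepsilon^{(t_0-K)m}).\tag{4.8}$$

**Step 1: $|e_j|\le C_jm$ for every $j$, and $c=c(e)$.**

We use induction on $j$. If the bounds hold for all indices below $j$, then (4.6) and (4.8) give
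$$\sum_{i\ge j}\frac{\Psi_i(x_{e_i},y_{e_i})}{M_i}\equiv O(\varepsilon^{(t_j-K)m})\pmod1.$$
Multiply by $2\delta$, and single out the term
$$p^j\delta E(\varepsilon^{e_j}+\varepsilon^{-e_j})/M_j.$$

What remains of each numerator is $p^{j+1}$ times a sum of at most $(2t_0+1)(2\Delta+1)$ traces $\gamma\varepsilon^b+\bar\gamma\varepsilon^{-b}$. Here $\gamma\in\mathcal O$, and both $\gamma$ and $\bar\gamma$ are $O(a+1)=O(\varepsilon^m)$.

Reducing $b$ modulo $L_i$ changes such a trace by an integer multiple of $M_i$. So in the $i$-th numerator we may assume $|b|\le(L_i-1)/2$. Now use
$$\frac1{M_i}=(\varepsilon-1)\,\varepsilon^{-(L_i+1)/2}\big(1+O(\varepsilon^{-L_i})\big).$$
The smaller half of the singled-out term is $O(\varepsilon^{(g-K)m})$, so it can be absorbed in the error. We obtain, for some $z\in\mathbb Z$,
$$p^j\gamma_0\varepsilon^{b_0}+p^{j+1}\sum_{r=1}^N\gamma_r\varepsilon^{b_r}-z=O(\varepsilon^{(t_j-K)m}).\tag{4.9}$$
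Here all $\gamma_r$ lie in $\mathcal O$, all $b_r$ are negative integers, and
$$\gamma_0=\delta E(\varepsilon-1),\qquad b_0=|e_j|-(L_j+1)/2.$$
All $\gamma_r$ and $\bar\gamma_r$ are $O(\varepsilon^{gm})$. Hence so is $z$.

Suppose that
$$b_0>(t_j-K)m+(N+1)(2g+1)m.\tag{4.10}$$
By the pigeonhole principle, there is $h\ge(t_j-K)m$ such that the interval $(h,\,h+(2g+1)m]$ lies below $b_0$ and contains no $b_r$. Let $U\in\mathcal O$ be the sum of those terms on the left of (4.9) whose exponents exceed $h$. This includes the first term and also $-z$, whose exponent is 0.

By (4.9), $U=O(\varepsilon^{gm+h})$. Conjugating term by term gives $\bar U=O(\varepsilon^{gm-h-(2g+1)m})$. So the integer $U\bar U$ is $O(\varepsilon^{-m})$, and therefore $U=0$.

It follows that $p^j\mid z$, and that $\gamma_0\varepsilon^{b_0}$ is congruent modulo $p$ to a rational integer. It is then congruent to its own conjugate:
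$$\delta E(\varepsilon-1)\varepsilon^{b_0}\equiv-\delta E(\varepsilon-1)\varepsilon^{-b_0-1}\pmod p.$$
The element $\varepsilon-1$ has norm $-2$, and $p\nmid2\delta E$. Thus $\varepsilon^{2b_0+1}\equiv-1\pmod p$. This is impossible, because $\varepsilon$ has odd order modulo $p$.

So (4.10) fails. Since $(L_j+1)/2=Km+O(1)$, we get $|e_j|\le C_jm$, which completes the induction.

Both sides of the congruence in (4.8) are now $O(\varepsilon^{(t_{J+1}-K)m})=O(\varepsilon^{-m})$. They are therefore equal, which means $c=c(e)$.

**Step 2: the $e_j$ with $j\le n$ are multiples of a large divisor of $m$.**

Write $l=e_0$ and $l'=e_J$. By (4.5) and (4.1), test A$_i$ says $x_k\equiv x_{l'}$, and test B$_i$ says $x_{lk}\equiv x_m$, each to its own modulus. Lemma 6(a) gives
$$k\equiv\pm l',\qquad lk\equiv\pm m\pmod{m+i}\qquad(i\in I).$$
So $(ll')^2-m^2$ is divisible by five pairwise coprime numbers, each at least $m$. By Step 1 it is $O(m^4)$. Hence
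$$|ll'|=m.$$

Test C$_j$ says $x_{e_jk}\equiv x_0$, so $m\mid e_jk$. Since $k\equiv\pm l'\pmod m$, this gives $l\mid e_j$. Write $e_j=lq_j$ for $0\le j\le n$. Then $q_0=1$ and $q_j=O(m)$.

The lower bound in (4.2), together with (4.7), gives
$$a+1=O(\varepsilon^{|l|}),\qquad|l'|\le|l|+O(1).$$
In particular, $m=O(l^2)$.

**Step 3: the $q_j$ satisfy (2.1).**

Take a test of type D, and put $S=S_d(\varepsilon^l)$. By (A2) and Lemma 6(c), $S\mid S_d(\varepsilon^m)$. So $S$ is prime to $dp$, by (A1) and (A3).

By (4.5) and Lemma 6(c), $S\mid c$. Thus $1-Qc$ is prime to $S$, and the requirement of the test gives $S^{s+1}\mid c$. Applying (4.5) and Lemma 6(c) again, we find
$$S\ \Big|\ \sum_j\lambda_jq_j^s.$$
This sum is $O((a+1)m^2)=O(\varepsilon^{|l|}l^4)$, whereas $S>\varepsilon^{2|l|}$. Since $m$ is large, so is $|l|$, and the sum must vanish. By Lemma 4, $a\in A$. ∎

### 4.5 Proof of Proposition 7(b)

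We will choose $k$ by the Chinese remainder theorem. This needs one more coprimality property. Call an admissible $m$ *good* if, for every test of type D, the number $S_d(\varepsilon^m)$ is prime to all $m+i$ $(i\in I)$ and all $L_j(m)$. By (P2), the index 1 is good.

**Lemma 8.** If $m$ is good, there is $\mu'$ such that $m\ell$ is good for every sufficiently large prime $\ell\equiv1\pmod{\mu'}$.

*Proof.* Let $\mu'$ be divisible by $\mu$, and by $dm$ and $y_{dm}$ for every $d$ belonging to a test of type D. Write any one of the linear functions as $L(T)=\sigma T+\rho$. Then either $L(T)=T$, or $\rho>\sigma>0$.

Suppose that a prime $r$ divides both $S_d(\varepsilon^{m\ell})$ and $L(m\ell)$. The order of $\varepsilon$ modulo $r$ divides $dm\ell$.

If it divides $dm$, then $r\mid y_{dm}$. Hence $\varepsilon^{m\ell}\equiv\varepsilon^m$ and $L(m\ell)\equiv L(m)$ modulo $r$. This contradicts the goodness of $m$.

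Otherwise $r\equiv\pm1\pmod\ell$, by (∗). For large $\ell$ this excludes $r\mid m\ell$, so $\rho>\sigma$. Write $\sigma m\ell+\rho=rw$. The positive integer $w$ is bounded independently of $\ell$, and $w\equiv\pm\rho\pmod\ell$. So $w=\rho$ for large $\ell$, and $\rho\mid\sigma m\ell$. By (A2), $\rho$ is prime to $m\ell$. Thus $\rho\mid\sigma$, a contradiction. ∎

Now let $a\in A$, and fix a solution $q$ of (2.1) with $q_0=1$. For each test $\tau$ of type D, define $f_\tau\in\mathcal A$ by
$$f_\tau[b]=\sum_j\lambda_jy_{dbq_j}^{\,s}.$$
We make three successive choices, using Lemma 8 and Dirichlet's theorem.

*First,* choose a good $l_0$ so large that $f_\tau[l_0]\ne0$ whenever $f_\tau\ne0$.

*Second,* choose a large prime $l'\ge\max_j|q_j|$ such that $l_0l'$ is good. Put
$$h_\tau=S_d(u^{l'})/S_d(u)\in\mathcal A.$$
Up to a power of $u$, this is the $dl'$-th cyclotomic polynomial. So any prime $r$ dividing $h_\tau[l_0]$ satisfies $r=l'$ or $l'\mid r^2-1$, and hence $r\ge l'-1$. Taking $l'$ large enough, we ensure two things for every nonzero $f_\tau$: it has no common zero with $h_\tau$, and $f_\tau[l_0]$ is prime to $h_\tau[l_0]$.

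*Third,* for every nonzero $f_\tau$, choose a positive integer $\beta_\tau$ in the ideal $(f_\tau,h_\tau)$ of $\mathcal A$. Take a prime $\ell$, as large as we please, such that $l_0l'\ell$ is good and $\varepsilon^\ell\equiv\varepsilon$ modulo every $\beta_\tau$. Put
$$l=l_0\ell,\qquad m=ll'.$$
A common prime factor of $f_\tau[l]$ and $h_\tau[l]$ would divide $\beta_\tau$, and hence both values at $l_0$. Therefore
$$\gcd(f_\tau[l],h_\tau[l])=1\quad\text{whenever }f_\tau\ne0.\tag{4.11}$$

Set $e_j=lq_j$ for $j\le n$, set $e_J=l'$, and let $c=c(e)$. Since $|e_j|\le m$, formula (4.7) gives $c/\Gamma=\alpha_0x_{\Delta l}+O(1)$ as $\ell\to\infty$. Since $l\le m/2$, for large $\ell$ we have
$$(a+1)^\Delta\Gamma\le c\le x_m^\Delta\Gamma.$$

For each test of type D there is an integer $\kappa_\tau$ with
$$c(1-\kappa_\tau c)\equiv0\pmod{E_\tau}.$$
To see this, put $S=S_d(\varepsilon^l)$. Then $E_\tau=S^{s+1}h_\tau[l]^{s+1}$, and $c\equiv\pi f_\tau[l]\pmod{E_\tau}$. If $f_\tau=0$, any $\kappa_\tau$ works. Otherwise $S^{s+1}\mid c$ by Lemma 6(c), and $c$ is prime to $h_\tau[l]$ by (4.11) and (A1). Let $\kappa_\tau$ be an inverse of $c$ modulo $h_\tau[l]^{s+1}$.

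Now choose $k\ge0$ satisfying

- $k\equiv e_j\pmod{L_j(m)}$ for $0\le j\le J$;
- $k\equiv l'\pmod{m+i}$ for $i\in I$;
- $k\equiv l'\pmod{d_\tau}$ for tests of types A and B;
- $k\equiv0\pmod{d_\tau}$ for tests of type C;
- $k\equiv\kappa_\tau\pmod{E_\tau}$ for tests of type D.

These moduli are pairwise coprime, by (A1)–(A3) and the goodness of $m$. Put $(P,Q)=(\chi_k(G),\psi_k(G))$.

Equation (4.3) holds. Congruence (4.4) holds because $(P,Q)\equiv(x_{e_j},y_{e_j})\pmod{M_j}$. By (4.1) and (4.5), the tests are satisfied as follows.

- In O, $P\equiv1$.
- In A$_i$, $k\equiv l'\pmod{d(m+i)}$, so $P\equiv x_k\equiv x_{l'}$.
- In B$_i$, $lk\equiv m\pmod{d(m+i)}$, so $P\equiv x_{lk}\equiv x_m$.
- In C$_j$, $dm\mid e_jk$, so $P\equiv x_{e_jk}\equiv1$.
- In D, $Q\equiv k\equiv\kappa_\tau$.

This proves Proposition 7. ∎

### 4.6 Combining the conditions

**Lemma 9.** Let $\mathbf t$ be a tuple of variables. Let $U\in\mathbb Z[\mathbf t]$, $V,D,H\in\mathbb Z[\mathbf t,X]$ and $B\in\mathbb Z[\mathbf t,X,P]$. There is $F\in\mathbb Z[\mathbf t,z]$ with the following property. For every integer tuple $\mathbf t$ with $D(\mathbf t,\pm\sqrt U)\ne0$, the equation $F(\mathbf t,z)=0$ has a solution $z\in\mathbb N$ if and only if there are integers $X,P$ with
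$$X^2=U,\qquad P^2=V,\qquad D\mid B,\qquad H>0.$$

*Proof.* The two equations have four complex solutions $(X,P)$, counted with multiplicity. To each attach the numbers
$$(\xi_0,\xi_1,\xi_2,\xi_3)=(B/D,\ P,\ X,\ 2H-1).$$
Let $D_*=D(\mathbf t,\sqrt U)\,D(\mathbf t,-\sqrt U)$, a nonzero integer. The numbers $D_*\xi_i$ are algebraic integers in a common field of degree at most 8. Their conjugates, and $D_*$, are polynomially bounded in $\mathbf t$.

A nonzero algebraic integer has norm at least 1 in absolute value. So there is a polynomial $\Lambda\in\mathbb Z[\mathbf t]$, always at least 1, with two properties. Every $|\xi_i|$ is at most $\Lambda$. The values of $\xi_i$ at two solutions are either equal or at distance between $1/\Lambda$ and $\Lambda$.

Put $\omega=\sum_{i=0}^3\xi_i(4\Lambda^2)^i$. Distinct solutions give distinct values of $\omega$, because the highest differing term dominates. If $\omega$ is rational, then $(X,P)$ is therefore fixed by every Galois conjugation, so $X,P\in\mathbb Z$.

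When $X,P\in\mathbb Z$, the number $\omega$ is an integer exactly when $D\mid B$. It is also nonzero and has the sign of $2H-1$. So we may take
$$F=\prod_{(X,P)}D\cdot(z-\omega).$$
This is an iterated norm of a polynomial, so it lies in $\mathbb Z[\mathbf t,z]$. ∎

**Proof of Theorem 1.** Fix a large integer $z_0$. For $a,z_1,z_2,z_3\in\mathbb N$, put $T=z_0+a+z_1$. Define integer polynomials $x,y$ in $X,T$ by the formal identity
$$x+y\sqrt3=\varepsilon\,(X+T\sqrt3)^\mu.$$
Substitute these in fixed polynomial representatives of the chosen elements of $\mathcal R$, and put
$$c=(a+1)^\Delta\Gamma+z_2,\qquad Q=z_3.$$

Write (4.4) as $M\mid B_*$, and write the requirement of test $\tau$ as $E_\tau\mid B_\tau$, with $x$ in place of $x_m$. Consider the following conditions on integers $X,P$:
$$X^2=3T^2+1,\qquad P^2=(G^2-1)Q^2+1,$$
$$\frac{B_*}M+\sum_\tau\frac{B_\tau}{E_\tau}\in\mathbb Z,\qquad X(x^\Delta\Gamma)^2-z_2^2>0.\tag{4.12}$$

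Suppose they hold. The inequality forces $X>0$. So $(X,T)=(x_b,y_b)$ for a large $b$, and $(x,y)=(x_m,y_m)$ with $m=1+\mu b$. This $m$ is large and admissible, and $x_m\ge X>a$. The inequality also gives $z_2<x_m^{\Delta+1}\Gamma$, so (4.2) holds.

By (A1), the fractions in (4.12) have integer numerators and pairwise coprime denominators. So each of them is an integer. Thus $\Sigma(a,m)$ is satisfied, and $a\in A$ by Proposition 7(a).

Conversely, if $a\in A$, Proposition 7(b) gives $z_1,z_2,z_3\in\mathbb N$ and integers $X,P$ satisfying (4.12).

It remains to apply Lemma 9 with $\mathbf t=(a,z_1,z_2,z_3)$. The common denominator $ME$ has only finitely many zeros on the conic. It is therefore nonzero for both values of $X$ once $z_0$ is large.

The rational coefficients can be cleared by fixed positive constants. In the second equation this replaces $P$ by $\tilde P=\beta P$ for a fixed integer $\beta$. No new solutions arise: the first equation and the inequality make $G$ an integer, so $\tilde P^2=\beta^2((G^2-1)Q^2+1)$ forces $\beta\mid\tilde P$.

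Lemma 9 now gives the required polynomial $F(a,z_1,z_2,z_3,z_4)$. ∎

## References

1. M. Davis, *Arithmetical problems and recursively enumerable predicates*, J. Symbolic Logic 18 (1953), 33–41.
2. M. Davis, H. Putnam and J. Robinson, *The decision problem for exponential Diophantine equations*, Ann. of Math. 74 (1961), 425–436.
3. J. P. Jones, *Classification of quantifier prefixes over Diophantine equations*, Z. Math. Logik Grundlag. Math. 27 (1981), 403–410.
4. J. P. Jones, *Universal Diophantine equation*, J. Symbolic Logic 47 (1982), 549–571.
5. Yu. V. Matiyasevich, *Enumerable sets are Diophantine*, Dokl. Akad. Nauk SSSR 191 (1970), 279–282.
6. Yu. V. Matiyasevich, *Arithmetical representations of enumerable sets with a small number of quantifiers*, Zap. Nauchn. Sem. LOMI 32 (1972).
7. Yu. V. Matiyasevich and J. Robinson, *Two universal 3-quantifier representations of recursively enumerable sets* (1974); English translation, arXiv:0802.1052.
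8. Yu. V. Matiyasevich and J. Robinson, *Reduction of an arbitrary Diophantine equation to one in 13 unknowns*, Acta Arith. 27 (1975), 521–553.
9. R. M. Robinson, *Arithmetical representation of recursively enumerable sets*, J. Symbolic Logic 21 (1956), 162–186.
10. J. M. Rojas, *On the complexity of Diophantine geometry in low dimensions*, extended abstract, arXiv, November 1998.
11. J. M. Rojas, *Uncomputably large integral points on algebraic plane curves?*, Theoret. Comput. Sci. 235 (2000); arXiv:math/9809009.
12. Z.-W. Sun, *Mixed quantifier prefixes over Diophantine equations with integer variables*, arXiv:2103.08302.
13. Z.-W. Sun, *On Hilbert's tenth problem over the integers with few unknowns*, arXiv:2609.01594.
14. Z.-W. Sun, *27 unknowns for Hilbert's tenth problem over the rationals*, arXiv:2610.20691.
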